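# Nearly Linear Inapproximability of Learning Programs and Partial MCSP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that it is NP-hard, under randomized reductions, to approximate the length of the shortest program consistent with given labeled $n$-bit examples within a factor $n^{1-\varepsilon}$, for every $\varepsilon>0$. In fact, it is hard to tell whether the labels are a parity of $n^{\varepsilon}$ bits, or whether no program of length $n^{1-\varepsilon}$, however slow, predicts them with advantage more than $2^{-n^{1-\varepsilon}}$. The previous factor, due to Hirahara, was $n^{1/\mathrm{poly}\log\log n}$. The exponent $1$ is optimal.

We also show that the minimum circuit size of a partial truth table of length $N$ cannot be approximated in polynomial time within $(\log N)^{1-o(1)}$, unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(n^{O(\log\log n)})$. The previous factor was $(\log N)^{\alpha}$ for a small constant $\alpha$.

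Both results follow from one transformation of systems of span programs into labeled examples. For the first we apply it to the recent nearly linear hardness of the minimum distance problem. For the second we construct small span programs that share their keys and whose gap is nearly linear in their size.

## 1 Introduction

A learning algorithm receives labeled examples and looks for a short hypothesis that explains them. Most NP-hardness results for learning restrict the form of the hypothesis. Ko [Ko91] asked what happens when the hypothesis may be any program and only its length and running time are restricted.

**Definition 1.1 (Learning programs).** The input is an integer $s$ and a distribution $\mathcal E$ on $\{0,1\}^n\times\{0,1\}$, given by a sampling circuit or a list of examples. Approximating within a factor $g$ means distinguishing two cases.

- *Yes:* some polynomial-time program $M$ of length at most $s$ has $M(x)=b$ for all $(x,b)$ in the support of $\mathcal E$.
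- *No:* no program of length at most $gs$ does.

Two obstacles limit the factor $g$ for which one can hope to prove hardness. If the labels are a parity of the input bits, Gaussian elimination finds a consistent program of length $n+O(\log n)$. For general targets, Hirahara [Hir22] observed that NP-hardness at a factor slightly above $n$ would base the average-case hardness of NP on its worst-case hardness. Both obstacles appear at a factor linear in $n$.

The known hardness is far below this. In the following theorem, *Partial MCSP* is the problem of finding the least size of a circuit consistent with a table in $\{0,1,*\}^N$, where $N=2^n$.

**Theorem 1.2 ([Hir22]).** Under randomized reductions, learning programs is NP-hard to approximate within $n^{1/(\log\log n)^{O(1)}}$, and Partial MCSP is NP-hard to approximate within $(\log N)^{\alpha}$ for some constant $\alpha>0$.

For learning programs this leaves every polynomial factor open. We determine the exponent. The *advantage* of $M$ on $\mathcal E$ is $\Pr[M(x)=b]-\Pr[M(x)\ne b]$.

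**Main Theorem 1.3.** For every $\varepsilon\in(0,1/2)$, the following cases are NP-hard to distinguish under randomized many-one reductions. The input $\mathcal E$ is the uniform distribution on a subspace of $\mathbb F_2^n\times\mathbb F_2$, given by a basis.

- *Yes:* the label is a parity of at most $n^{\varepsilon}$ bits of $x$, computed by a polynomial-time program of length at most $n^{\varepsilon}$.
- *No:* every program of length at most $n^{1-\varepsilon}$, with no time bound, has advantage at most $2^{-n^{1-\varepsilon}}$.

The same holds for an explicit list of $n$ examples, with advantage $2n^{-\varepsilon/3}$ in the No case.

A nearly linear factor persists when the target is much larger than an example.

**Theorem 1.4.** For all constants $\varepsilon\in(0,1)$ and $c\ge1$, the following cases are NP-hard to distinguish under randomized many-one reductions, given a sampler for $\mathcal E$ and $s\ge n^c$.

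- *Yes:* the label is computed by a circuit of size $s$, and by a polynomial-time program of length $s$.
- *No:* every circuit of size $sn^{1-\varepsilon}$, and every program of that length, has advantage $o(1)$.

Our second main result concerns truth tables. Here an example has only $\log N$ bits.

**Main Theorem 1.5.** There is a randomized reduction that maps a 3CNF $\varphi$, in time $|\varphi|^{O(\log\log|\varphi|)}$, to a partial truth table of length $N=2^n$ and an integer $s$ with the following properties.

- If $\varphi$ is satisfiable, some circuit of size $s$ is consistent with the table.
- Otherwise, with probability $1-o(1)$, every consistent circuit has size at least
$$s\cdot n\big/2^{O((\log n)^{2/3}\log\log n)}=s\cdot(\log N)^{1-o(1)}.$$

### Secret sharing and span systems

We follow Hirahara's plan of encoding secret shares as examples [Hir22]. The label is a secret. The example contains all the shares, each masked using its own key. The keys are chosen once by the reduction, and a program that stores an authorized set of keys can recover the label.

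The ratio between the approximation factor and the example length is governed by the efficiency of the sharing scheme. To reach $n^{1-\varepsilon}$ we need a scheme with about $n$ shares whose gap is also about $n$. Hirahara's schemes come from monotone formulas obtained from low-error PCPs, and these lose a large power. We use span programs instead, which give one share per column [KW93].

### Proof Overview

A *span system* is a list of span programs, called tests, whose columns are labeled by keys from a common pool. We show that a short predictor can be replaced by a small set of keys, with a loss that decays exponentially in the number of further keys that a test requires. The proof conditions on the event that a fixed predictor succeeds. It then applies the dense decomposition of Göös, Lovett, Meka, Watson and Zuckerman [GLMWZ16], in the way it is used for preprocessing attacks [CDGS18]. Keys of logarithmic length suffice.

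Theorems 1.3 and 1.4 follow quickly from this transformation and a theorem of Hair and Sahai [HS26] on the minimum distance of codes.

That theorem does not give Theorem 1.5. Its span program has polynomially many columns, whereas a truth table allows about $\log N$ columns per test. We therefore attach a small span program to each edge of a Label Cover instance. A label is too long to index a column, so it is cut into blocks and hashed to a short *fingerprint*. A linear equation either exposes one block or absorbs it into the fingerprint. We prove that every sparse solution agrees, on all fingerprints, with a sum of few honest solutions. This exact statement lets neighboring tests share keys.

Two ideas in this construction are borrowed. Summing marginals with cancellation goes back to [ABSS97, DKRS03]. Following uniquely matched labels through point, line and plane tables, with the expanders of Kalev and Ta-Shma [KT22] supplying uniqueness, is from [HS26]. We add the additive fingerprint, the exact decomposition, and the decoding of shared tables.

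### Further Background and Motivation

Occam's razor [BEHW87] says that compressing examples suffices for learning. Theorem 1.3 shows that for sparse parities it is hard to compress much better than Gaussian elimination does. Fix constants $c$ and $\varepsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no polynomial-time weak learner for parities of $k$ variables outputs efficient programs of length $k^{c}n^{1-\varepsilon}$. To see this, apply the theorem with $\varepsilon/(c+1)$ and test the learner's output on fresh examples.

The closest recent work is by Hirahara and Nanashima [HN26]. They obtain a factor $\ell^{1-o(1)}$ for agnostic learning, where $\ell$ is the advice complexity of sampling the distribution. This parameter differs from the example length, and to our knowledge their result implies none of the theorems above. Goldberg and Kabanets [GK25] relate NP-hardness of learning to witness encryption.

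Polynomial hardness for the closest vector and nearest codeword problems was first proved by OpenAI and then sharpened by Song; see the accounts in [HS26, Gao26]. Song's theorem could replace that of Hair and Sahai in our proof.

### Further Discussion

The reduction in Theorem 1.5 is slightly superpolynomial, because it uses parallel repetition. We do not prove NP-hardness at that factor, and we say nothing about total truth tables. We also do not reach a linear factor. Section 5.3 shows that reductions like ours cannot reach $12n$ unless $\mathrm{NP}\subseteq\mathrm{coAM}$.

### Organization

Section 2 collects notation and tools. Section 3 defines span systems and their examples, and Section 4 proves the soundness of this encoding. Section 5 derives the main theorems from two span systems, which are constructed in Section 6.

## 2 Preliminaries

### 2.1 Notation

Logarithms are to base 2. Programs are binary strings run on a fixed efficient universal machine. A program that fails to output a bit is treated as outputting $0$. There are fewer than $2^{S+1}$ programs of length at most $S$.

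Circuits have fan-in two. Those with $n$ inputs and size $S$ compute at most $2^{O(S\log(S+n))}$ functions. Every Boolean function of $\ell$ bits has a circuit of size $O(2^\ell/\ell)$ [Lup58]. Instances of bounded size can be decided directly, so we assume throughout that growing parameters are large.

We identify finite sets with vectors over $\mathbb F_2$, so addition is symmetric difference. For a map $\phi$ and a set $Z$, let $\phi_*Z$ be the set of points with an odd number of preimages in $Z$. This operation is linear, respects composition, does not increase size, and preserves the parity of the size. An element of $Z$ is *isolated* under $\phi$ if no other element of $Z$ has the same image. The image of an isolated element lies in $\phi_*Z$.

### 2.2 Label Cover

An instance is a bipartite graph with a map $\pi_e:\Sigma\to\Sigma$ on each edge. A labeling satisfies $e=(u,v)$ if $\pi_e$ sends the label of $u$ to that of $v$. The value is the largest fraction of edges that a labeling satisfies. The $t$-fold product has $t$-tuples as vertices, edges and labels, and its maps act coordinatewise.

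**Theorem 2.1 ([Fei98, Raz98]).** There are a constant $\beta>0$ and a polynomial-time reduction from 3CNFs $\varphi$ to biregular Label Cover instances with $|\Sigma|=7$ and $E_0\ge|\varphi|$ edges, such that the following holds for every $t$. The $t$-fold product has value $1$ if $\varphi$ is satisfiable, and at most $2^{-\beta t}$ otherwise.

### 2.3 Lossless families

**Definition 2.2.** Let $G$ be a finite abelian group. Maps $h_a:X\to G$, indexed by $a\in A$, are *$(K,\eta)$-lossless* if every $Z\subseteq G\times X$ with $|Z|\le K$ satisfies
$$\mathbb E_a\,\big|\{g+h_a(x):(g,x)\in Z\}\big|\ge(1-\eta)|Z|.$$

For $a\in A^j$, define $\phi_a:G\times X^j\to G$ by $\phi_a(g,x_1,\dots,x_j)=g+\sum_i h_{a_i}(x_i)$.

**Claim 2.3.** Suppose the family is $(K,\eta)$-lossless, and let $Z\subseteq G\times X^j$ with $|Z|\le K$. For uniform $a\in A^j$, the expected number of elements of $Z$ that are not isolated under $\phi_a$ is at most $2j\eta|Z|$.

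*Proof.* Absorb $x_1,\dots,x_j$ into the first coordinate one at a time. At each step, split the current image according to the later coordinates and apply Definition 2.2 to each part. This gives $\mathbb E|\phi_a(Z)|\ge(1-j\eta)|Z|$. A fiber of size $v\ge2$ has $v\le2(v-1)$, so at most $2(|Z|-|\phi_a(Z)|)$ elements are not isolated. ∎

Our lossless families come from multiplicity codes.

**Theorem 2.4 ([KT22]).** Let $Q$ be prime and $15\le \ell\le D\le Q$. For every nonempty set $Z$ of polynomials over $\mathbb F_Q$ of degree less than $D$,
$$\sum_{a\in\mathbb F_Q}\big|\{f\bmod (Y-a)^\ell:f\in Z\}\big|\ \ge\ \Big(Q-\frac{D(\ell+1)}2\,(Q|Z|)^{1/(\ell+1)}\Big)|Z|.$$

In [KT22] the residue of $f$ is written as its derivatives of orders $0,\dots,\ell-1$ at $a$.

## 3 Span systems

### 3.1 Tests and deficiency

**Definition 3.1 (Span system).** A span system of *width* $\Delta$ consists of a finite set $\mathcal C$ of *keys* and a set of *tests*, named by binary strings of a common length. A test $j$ has a matrix $B_j$ over $\mathbb F_2$ with $\Delta$ columns, a target vector $t_j$, and an injective map $c_j:[\Delta]\to\mathcal C$. A *solution* of $j$ is a vector $y$ with $B_jy=t_j$.

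**Definition 3.2 (Deficiency).** For $\mathcal K\subseteq\mathcal C$, let
$$\operatorname{def}_j(\mathcal K)=\min_{y:\,B_jy=t_j}\big|\{i:y_i=1,\ c_j(i)\notin\mathcal K\}\big|,$$
which is $\infty$ if there is no solution. We say that $\mathcal K$ *opens* $j$ if $\operatorname{def}_j(\mathcal K)=0$.

### 3.2 The example distribution

Put $\Lambda=4\lceil\log(2\Delta)\rceil$. A *key assignment* $f$ gives a vector $f_c\in\mathbb F_2^\Lambda$ to each $c\in\mathcal C$.

**Definition 3.3.** The distribution $\mathcal E_f$ is sampled as follows.

1. Choose a uniform test $j$, a uniform vector $\rho$ indexed by the rows of $B_j$, and uniform $z_1,\dots,z_\Delta\in\mathbb F_2^\Lambda$.
2. With $B_{j,i}$ the $i$th column, put $m_i=\langle\rho,B_{j,i}\rangle+\langle f_{c_j(i)},z_i\rangle$.
3. Output $x=(j,z_1,\dots,z_\Delta,m_1,\dots,m_\Delta)$ with label $b=\langle\rho,t_j\rangle$.

Apart from the name of the test, an example has $\Delta(\Lambda+1)$ bits.

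**Proposition 3.4 (Reconstruction).** If $y$ is a solution of $j$, then every example for $j$ satisfies
$$b=\sum_{i:\,y_i=1}\big(m_i+\langle f_{c_j(i)},z_i\rangle\big).$$

*Proof.* The right side equals $\langle\rho,B_jy\rangle=\langle\rho,t_j\rangle$. ∎

## 4 From keys to programs

A short program need not store whole keys. It may hold a little information about each of many keys, or about their combinations. The next theorem shows that this does not help it. The candidate predictors may depend on the span system in any way, but not on $f$.

**Theorem 4.1 (Soundness of the encoding).** Fix a span system, a family $\mathcal M$ of at most $2^S$ Boolean functions, and $\sigma>0$. Let
$$\gamma=\max_{|\mathcal K|\le 2(S+\sigma)/\Lambda}\ \mathbb E_j\Big[2^{-\Lambda\operatorname{def}_j(\mathcal K)/8}\Big].$$
With probability at least $1-2^{-\sigma}$ over uniform $f$, every $M\in\mathcal M$ has advantage at most $\gamma$ on $\mathcal E_f$.

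*Proof.* Suppose not. Then a single $M$ has advantage greater than $\gamma$ for more than a $2^{-S-\sigma}$ fraction of the assignments $f$. Let $\mu$ be uniform on these assignments.

**The keys known to $M$.** Choose an inclusion-maximal $\mathcal K\subseteq\mathcal C$ for which some value $\kappa$ has
$$\mu(f_{\mathcal K}=\kappa)\ge2^{-\Lambda|\mathcal K|/2}.$$
The empty set qualifies, so $\mathcal K$ exists. The left side is at most $2^{S+\sigma-\Lambda|\mathcal K|}$, and hence $|\mathcal K|\le2(S+\sigma)/\Lambda$.

Let $\nu$ be $\mu$ conditioned on $f_{\mathcal K}=\kappa$. By maximality, every $J$ disjoint from $\mathcal K$ and every value $\kappa'$ satisfy
$$\nu(f_J=\kappa')\le2^{-\Lambda|J|/2}.\tag{4.1}$$

The advantage of $M$, averaged over $f\sim\nu$, exceeds $\gamma$. We obtain a contradiction by showing that on each test $j$ this average is at most $2^{-\Lambda\delta/8}$, where $\delta=\operatorname{def}_j(\mathcal K)$.

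**A single test.** The bound is trivial for $\delta=0$, so let $\delta\ge1$ and drop the subscript $j$. Let $I$ be the set of columns whose keys lie in $\mathcal K$, let $O$ be its complement, and let $W$ be the span of the columns in $I$.

Condition on $z_i$ and $\langle\rho,B_i\rangle$ for $i\in I$. This fixes $m_I$ and leaves $\rho$ uniform on a coset of $W^\perp$. The variables $\rho$, $z_O$ and $f$ remain independent. For each $z=z_O$, expand
$$(-1)^{M(x)}=\sum_{y\in\mathbb F_2^O}\widehat M_z(y)\,(-1)^{\langle y,m_O\rangle},\qquad\sum_y\widehat M_z(y)^2=1.$$
We have
$$\langle y,m_O\rangle+b=\langle\rho,B_Oy+t\rangle+\sum_{i\in O}y_i\langle f_{c(i)},z_i\rangle.$$
Averaging over $\rho$ eliminates every $y$ outside $\mathcal Y=\{y:B_Oy+t\in W\}$. Each $y\in\mathcal Y$ extends to a solution, so it has weight $|y|\ge\delta$.

Put $\theta_y(z)=\mathbb E_{f\sim\nu}(-1)^{\sum_iy_i\langle f_{c(i)},z_i\rangle}$. Then $\mathbb E_z\theta_y(z)^2$ is the probability that two independent samples from $\nu$ agree on the keys $c(i)$ with $y_i=1$. These are $|y|$ distinct keys outside $\mathcal K$, so by (4.1) the probability is at most $2^{-\Lambda|y|/2}$.

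By Cauchy–Schwarz, the square of the conditional advantage is at most
$$\sum_{y\in\mathcal Y}\mathbb E_z\theta_y(z)^2\le\sum_{i\ge\delta}\big(\Delta\,2^{-\Lambda/2}\big)^i\le\sum_{i\ge\delta}\big(2^{-\Lambda/4}/2\big)^i\le2^{-\Lambda\delta/4}.$$
Here we used $2\Delta\le2^{\Lambda/4}$. Averaging over the conditioning completes the proof. ∎

## 5 Proof of the Main Theorems

### 5.1 Building Blocks

We need two span systems, both constructed in Section 6. The first has a single wide test.

**Theorem 5.1 (Global system).** For every $\alpha\in(0,1)$, given $B$ with $\Delta$ columns and a target $t$, it is NP-hard to distinguish whether $By=t$ has a solution of weight at most $\Delta^\alpha$, or every solution has weight greater than $\Delta^{1-\alpha}$.

The second has many narrow tests.

**Theorem 5.2 (Local system).** Let $\varphi$ and $E_0$ be as in Theorem 2.1, and let $r$ be a large integer. There is $E=E_0^{\Theta(r)}$ such that one can construct, in time $(E2^r)^{O(1)}$, a span system with the following properties.

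- **Size.** The width is $\Delta\le2^{r+O(r^{2/3}\log r)}$. The columns are partitioned into $\tau\le2^{O(r^{2/3})}$ *tables*, in the same way for all tests.
- **Ownership.** There are three classes of *nodes*, with $E$ nodes each, and every table belongs to one class. A test is named by a triple of nodes, one per class. The key of a column is the pair consisting of that column and the test's node of the corresponding class. Every test has a solution.
- **Completeness.** If $\varphi$ is satisfiable, each node can select one column in each table of its class so that, in every test, the selected columns form a solution.
- **Soundness.** If $\varphi$ is unsatisfiable, every set of at most $E2^r/10$ keys opens at most a $1/6$ fraction of the tests.

### 5.2 Putting the pieces together

In each reduction we choose $f$ uniformly at random and output $\mathcal E_f$ in the required form.

**Proof of Theorem 1.3.** Apply Theorem 5.1 with $\alpha=\varepsilon/2$. Regard $(B,t)$ as a single test with a separate key for each column. Then $n=\Delta(\Lambda+1)$. The example and its label are linear in $(\rho,z)$, so $\mathcal E_f$ is uniform on a subspace whose basis we can compute.

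In the Yes case, Proposition 3.4 expresses $b$ as a parity of at most $\Delta^{\varepsilon/2}(\Lambda+1)$ bits. Listing their positions gives a program of length at most $n^\varepsilon$.

In the No case, apply Theorem 4.1 with $S=n^{1-\varepsilon}+1$ and $\sigma=n^{1-\varepsilon}$. Since $n=O(\Delta\log\Delta)$, every admissible $\mathcal K$ has size at most $\Delta^{1-\varepsilon/2}/2$. Its deficiency is therefore at least $\Delta^{1-\varepsilon/2}/2$, and
$$\gamma\le2^{-\Lambda\Delta^{1-\varepsilon/2}/16}\le2^{-n^{1-\varepsilon}}.$$

For the explicit version, draw $n$ independent examples. By Hoeffding's inequality, the empirical advantage of a fixed program exceeds its true advantage by $n^{-\varepsilon/3}$ with probability at most $\exp(-n^{1-2\varepsilon/3}/2)$. A union bound over the $2^S$ programs finishes the proof. ∎

**Proof of Theorem 1.4.** Apply Theorem 5.1 with $\alpha=\varepsilon/4$. Take $J$ copies of the test with disjoint keys, where $J$ is the least power of two above $\Delta^{c+1}$. Then $n=\log J+\Delta(\Lambda+1)$. Put $s=\lceil CJ\Delta^\alpha\Lambda\rceil$ for a large constant $C$, so that $s\ge n^c$.

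In the Yes case, fix a solution of weight at most $\Delta^\alpha$. Proposition 3.4 needs at most $\Delta^\alpha\Lambda$ key bits, each a function of the name of the copy. Storing these functions gives both a circuit and a program of size at most $s$.

In the No case, take $S=\sigma=J\Delta^{1-2\alpha}\Lambda/4$. Every admissible $\mathcal K$ has at most $J\Delta^{1-2\alpha}$ keys. Opening a copy takes more than $\Delta^{1-\alpha}$ of them, so
$$\gamma\le\Delta^{-\alpha}+2^{-\Lambda/8}=o(1).$$
Finally, $S/s=\Omega(\Delta^{1-3\varepsilon/4})$. Hence the circuits and programs of size $sn^{1-\varepsilon}$ compute at most $2^S$ functions, and Theorem 4.1 applies. ∎

**Proof of Theorem 1.5.** Let $\lambda=\log\log E_0$. Apply Theorem 5.2 with $r=\lfloor\lambda-C\lambda^{2/3}\log\lambda\rfloor$, where the constant $C$ is large enough that $\Delta(\Lambda+1)\le\log E_0$. The example length is
$$n=3\lceil\log E\rceil+\Delta(\Lambda+1)=\Theta(\log E_0\cdot\log\log E_0).$$
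Thus $n=\Theta(\log E)$ and $\log n=r+O(r^{2/3}\log r)$.

Every test has a solution, so by Proposition 3.4 the example determines its label. Put this label in the truth table at each example in the support of $\mathcal E_f$, and put $*$ elsewhere. Each entry is computed by linear algebra, so the total time is $2^{O(n)}=|\varphi|^{O(\log\log|\varphi|)}$.

*Completeness.* For each node, store the positions of its selected columns and their keys. This takes $O(\tau\Lambda)$ bits per node. Each stored bit is a function of a node name of $\lceil\log E\rceil$ bits, so it has a circuit of size $O(E/\log E)$. The example contains the three node names. Once their data has been retrieved, the formula in Proposition 3.4 needs only $\mathrm{poly}(n)$ further gates. We may therefore take
$$s=\Theta(\tau\Lambda E/\log E).$$

*Soundness.* Take $S=\sigma=E2^r\Lambda/40$ in Theorem 4.1. Admissible sets have at most $E2^r/10$ keys, so $\gamma\le1/6+2^{-\Lambda/8}<1/3$. For a small constant $c'>0$, circuits of size $c'S/\log E$ compute at most $2^S$ functions. With probability $1-2^{-\sigma}$, none of them has advantage above $1/3$, so none is consistent with the table. The resulting factor is
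$$\Omega(2^r/\tau)\ \ge\ n\big/2^{O((\log n)^{2/3}\log\log n)}.\qquad∎$$

### 5.3 Optimality of the exponent

Gaussian elimination shows that the exponent in Theorem 1.3 cannot be improved. For large targets we have the following conditional limit. Its proof is an entropy argument in the spirit of [ABX08, SS22] and of Hirahara's observation mentioned above.

**Proposition 5.3.** Suppose a randomized polynomial-time reduction maps $\varphi$ to a sampler $\mathcal E$ and a bound $s$. Assume that $n$ and $s$ depend only on $\varphi$, that $s\le\mathrm{poly}(|\varphi|)$ and $ns\ge|\varphi|$, and that:

- if $\varphi$ is satisfiable, there is always a consistent program of length at most $s$;
- otherwise, with probability at least $9/10$, every program of length at most $12ns$ has advantage at most $1/3$.

Then $\mathrm{NP}\subseteq\mathrm{coAM}$.

*Proof.* Run the reduction and draw $q=5s$ independent examples $(x_i,b_i)$ from its output. Let
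$$h=H(b_1,\dots,b_q\mid x_1,\dots,x_q).$$
If $\varphi$ is satisfiable, a program of length at most $s$ determines the labels from the examples, so $h\le s+1$.

Suppose $\varphi$ is unsatisfiable. Consider the best predictor of $b_i$ from $x_1,\dots,x_q,b_1,\dots,b_{i-1}$. Given $\varphi$, it is computable by enumerating all coins. Hard-wiring $\varphi$, $i$ and the other examples turns it into a program with input $x_i$, of length at most
$$|\varphi|+q(n+1)+O(\log(ns))\le12ns.$$
Given $\mathcal E$, the $i$th example is independent of the others. So the predictor errs with probability at least $\frac9{10}\cdot\frac13$. The conditional entropy of a bit is at least twice its least prediction error. By the chain rule, $h\ge0.6q=3s\ge s+2$.

The number $h$ is a difference of entropies of two efficiently samplable distributions. Distinguishing the two cases is therefore in $\mathrm{AM}\cap\mathrm{coAM}$ [GV99]. ∎

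The same proof scales to quasi-polynomial time. It thus also limits reductions to Partial MCSP whose soundness, like ours, holds on average against all short programs.

## 6 Construction of the span systems

### 6.1 The global system

We use the following result for binary codes.

**Theorem 6.1 ([HS26, Theorem 1.6]).** Fix $\varepsilon\in(0,1)$. Given a parity-check matrix $H$ of a binary linear code of length $D$ and a positive integer $k$, it is NP-hard under deterministic many-one reductions to distinguish minimum distance at most $k$ from minimum distance greater than $D^{1-\varepsilon}k$. The zero code has infinite distance.

*Proof of Theorem 5.1.* Take $\varepsilon=\alpha/3$. If $k\ge D^{\varepsilon}$, the only No instance is the zero code, which we can recognize. So assume $k<D^\varepsilon$.

The parity checks of a binary BCH code give $p=k\lceil\log(D+1)\rceil$ linear forms $\ell_1,\dots,\ell_p$ on $\mathbb F_2^D$ that do not all vanish on any nonzero vector of weight at most $k$. Consider the following system in $y^1,\dots,y^p\in\mathbb F_2^D$:
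$$Hy^i=0\quad(1\le i\le p),\qquad\sum_i\ell_i(y^i)=1.$$
It has $\Delta=pD\le D^{1+\alpha/2}$ columns.

A nonzero codeword of weight at most $k\le\Delta^\alpha$, placed in a suitable block, is a solution. Conversely, every solution contains a nonzero codeword. In the No case its weight exceeds $D^{1-\alpha/3}\ge\Delta^{1-\alpha}$. ∎

### 6.2 The local system

**Parameters.** Put
$$L=2^r,\qquad d=\lceil r^{1/3}\rceil,\qquad\eta=\frac1{64d^3}.$$
Let $t$ be the least multiple of $d$ with $\beta t\ge2r+8$. We work with the $t$-fold product from Theorem 2.1, which has $E=E_0^t$ edges.

Split each label into $d$ blocks, each in $X=\Sigma^{t/d}$, so that $|X|=2^{O(r^{2/3})}$. The map on an edge acts blockwise, by maps $\pi_1,\dots,\pi_d:X\to X$.

**Lemma 6.2.** There is an explicit $(4L,\eta)$-lossless family $h_a:X\to G$, $a\in A$, with $|A|\le2^{d+1}$ and $|G|\le2^{r+O(r^{2/3}\log r)}$.

*Proof.* Choose a prime $Q\in[2^d,2^{d+1}]$ and let $A=\mathbb F_Q$. Identify $X$ with a set of polynomials of degree less than $k=\lceil\log_Q|X|\rceil=O(r^{1/3})$. Let
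$$\ell=\Big\lceil\frac{r+2+\log Q}{\log Q-3\log r}\Big\rceil=\Theta(r^{2/3}),$$
and let $G$ be the group of polynomials of degree less than $\ell$. Then $\log|G|=\ell\log Q=r+O(r^{2/3}\log r)$.

Define $h_a(x)=Y^\ell x\bmod(Y-a)^\ell$. The pair $(g,x)$ corresponds injectively to the polynomial $g+Y^\ell x$, whose residue is $g+h_a(x)$.

Apply Theorem 2.4 with $D=\ell+k$. For $|Z|\le4L$, the choice of $\ell$ gives $(Q|Z|)^{1/(\ell+1)}\le Q/r^3$. The relative loss is therefore at most $D(\ell+1)/(2r^3)=O(r^{-5/3})$, which is at most $\eta$. ∎

**The span program of an edge.** A *seed* is an element of $A$ marked *left* or *right*. In position $i$, a left seed $a$ acts as $h_a$ and a right seed $a$ acts as $h_a\circ\pi_i$. In either case, write $h^i_a$ for this map.

For each $I\subseteq[d]$ with $|I|\le2$, and each choice $a$ of seeds in the positions outside $I$, there is a table with one column for every element of $G\times X^I$. Tables with $|I|=0,1,2$ are called *points*, *lines* and *planes*. A vector on the columns is a family $T$ of sets $T_{I,a}\subseteq G\times X^I$. We write $T_a$ for $T_{\emptyset,a}$.

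There are two kinds of equations.

1. *Marginals.* Let $i\in I$, and let $a'$ extend $a$ by a seed in position $i$. Then $T_{I\setminus\{i\},a'}=\psi_*T_{I,a}$, where
$$\psi(g,x_I)=\big(g+h^i_{a'_i}(x_i),\,x_{I\setminus\{i\}}\big).$$
2. *Normalization.* One fixed point table has odd size.

A family satisfying the marginal equations is *consistent*. Each $\xi=(x_0,x_1,\dots,x_d)\in G\times X^d$ defines the *pure* family
$$T^\xi_{I,a}=\Big\{\Big(x_0+\sum_{i\notin I}h^i_{a_i}(x_i),\ x_I\Big)\Big\},$$
which is a solution.

There are $\tau\le d^2(2|A|)^d=2^{O(r^{2/3})}$ tables, and $\Delta\le\tau|G||X|^2$ columns, as required.

**Nodes and tests.** The three classes are as follows.

- Each left vertex has as many copies as its degree. These copies form the first class, which owns the points with only left seeds.
- The right vertices are copied in the same way. This class owns the points with only right seeds.
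- The edges form the third class, which owns all remaining tables.

Each class has $E$ nodes. A test consists of an edge and a copy of each endpoint, and it uses the span program of that edge. By biregularity, the node of each class in a uniform test is uniform.

**Lemma 6.3 (Completeness).** If $\varphi$ is satisfiable, the completeness condition of Theorem 5.2 holds.

*Proof.* Fix a labeling that satisfies every edge. On an edge whose left label is $(x_1,\dots,x_d)$, use the pure family of $(0,x_1,\dots,x_d)$. Its entries at points with only left seeds depend only on the left label. Its entries at points with only right seeds depend only on $(\pi_1(x_1),\dots,\pi_d(x_d))$, which is the right label. The other entries depend only on the edge. ∎

For soundness we first find one pure family inside any sparse consistent family. In the next lemma all seeds are left seeds, and $a\in A^d$ denotes such a point.

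**Lemma 6.4 (Finding a pure family).** Let $T$ be consistent, with all tables of size at most $4L$, and suppose $p=\mathbb E_{a\in A^d}|T_a|>0$. Then some $\xi\in G\times X^d$ has $\phi_a(\xi)\in T_a$ for at least $3/4$ of the points $a\in A^d$.

*Proof.* For $i\ne j$, let $P_{ij}(a)$ be the set that $T$ assigns to the plane through $a$ with free positions $i,j$. It does not depend on $a_i$ or $a_j$, and $T_a=(\phi_{(a_i,a_j)})_*P_{ij}(a)$. Say that an element of this plane is *isolated at $a$* if it is isolated under $\phi_{(a_i,a_j)}$. Let $N_{ij}(a)$ count the elements that are not, and put $N(a)=\sum_{i<j}N_{ij}(a)$.

By Claim 2.3, $\mathbb E N_{ij}\le4\eta\,\mathbb E|P_{ij}|$. Also $|T_a|\ge|P_{ij}(a)|-N_{ij}(a)$, so $\mathbb E|P_{ij}|\le2p$. Hence
$$\mathbb E N\le\binom d2\,8\eta p\le\frac p{16d}.\tag{6.1}$$

**Decoding at a point.** Call $w\in T_a$ *clean* if it has exactly one preimage in every $P_{ij}(a)$. At most $N(a)$ elements of $T_a$ are not clean.

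Let $w$ be clean. The line through $a$ in position $i$ is a marginal of $P_{ij}(a)$ for every $j\ne i$. So $w$ has exactly one preimage in that line, and its block $x_i$ equals the $i$th block of the preimage in each $P_{ij}(a)$. Thus the plane preimages agree on blocks $x_1,\dots,x_d$. Put $x_0=w-\sum_ih_{a_i}(x_i)$ and $\xi=(x_0,\dots,x_d)$. Then $\phi_a(\xi)=w$, and the preimage of $w$ in $P_{ij}(a)$ is the entry of $T^\xi$ in that plane. Call this entry $\xi_{ij}$.

Let $D_a$ be the set of tuples $\xi$ obtained from clean elements. The map $\phi_a$ is injective on $D_a$, and hence so is each map $\xi\mapsto\xi_{ij}$. By (6.1), $\mathbb E|D_a|\ge p/2$.

**Changing one seed.** Suppose $a$ and $a'$ differ only in position $j$. We claim that
$$|D_a\setminus D_{a'}|\le2N(a').\tag{6.2}$$
The planes $P_{ij}$, $i\ne j$, are the same for both points. At most $N(a')$ tuples $\xi\in D_a$ have an entry $\xi_{ij}$ that is not isolated at $a'$.

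For every other $\xi\in D_a$, the element $w'=\phi_{a'}(\xi)$ lies in $T_{a'}$ and has $\xi_{ij}$ as its only preimage in $P_{ij}$, for each $i\ne j$. Different such tuples give different $w'$. If $w'$ is clean, its decoded tuple has the same blocks as $\xi$ and the same image $w'$, so it equals $\xi$. At most $N(a')$ of the elements $w'$ are not clean. This proves (6.2).

**Changing all seeds.** Let $a,a'\in A^d$ be independent and uniform. Pass from $a$ to $a'$ one position at a time. Every intermediate point is uniform, so (6.1) and (6.2) give
$$\mathbb E|D_a\setminus D_{a'}|\le p/8\le\tfrac14\,\mathbb E|D_a|.$$
With $p_\xi=\Pr_a[\xi\in D_a]$, this says $\sum_\xi p_\xi^2\ge\frac34\sum_\xi p_\xi>0$. So some $p_\xi$ is at least $3/4$. ∎

Finding one pure family is not enough, since its right label might cancel against others. We therefore remove pure families until nothing remains.

**Lemma 6.5 (Exact decomposition).** Let $T$ be consistent, with all tables of size at most $L$. There is $Z\subseteq G\times X^d$ with $|Z|\le2L$ such that $T_a=\sum_{\xi\in Z}T^\xi_a$ at every point $a$, with seeds of either kind.

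*Proof.* While $p>0$, add to $T$ the pure family supplied by Lemma 6.4. Each addition lowers $p$ by at least $3/4-1/4=1/2$ and enlarges each table by at most one. Initially $p\le L$. So the process ends after at most $2L$ steps, and no table ever exceeds size $3L$.

Let $Z$ consist of the tuples used an odd number of times. The remaining family $T'=T+\sum_{\xi\in Z}T^\xi$ is consistent and vanishes at points with only left seeds.

We show $T'_a=\emptyset$ by induction on the number of right seeds in $a$. Let position $i$ hold a right seed, and consider the line through $a$ in that position. By induction, its marginals under all left seeds are empty. By Claim 2.3, a nonempty set of size at most $3L$ has an isolated element, and hence a nonempty marginal, under some left seed. So the line is empty, and so is its marginal $T'_a$. ∎

The set $Z$ depends on the test. The next lemma confines it to a list that depends on one node only.

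**Lemma 6.6 (Lists).** Let $K_a\subseteq G$, $a\in A^d$, be sets of size at most $L$. Let $\mathcal Z$ consist of all $Z\subseteq G\times X^d$ with $|Z|\le2L$ and $(\phi_a)_*Z\subseteq K_a$ for every $a$. Then the union of the members of $\mathcal Z$ has at most $4L$ elements.

*Proof.* Let $Z_1,Z_2\in\mathcal Z$ and $Z=Z_1+Z_2$. Then $|Z|\le4L$ and $(\phi_a)_*Z\subseteq K_a$ for every $a$. Since $2d\eta\le1/2$, Claim 2.3 gives an $a$ under which at least half of $Z$ is isolated. So $|Z|\le2L$, and $\mathcal Z$ is a linear space.

A uniform member of $\mathcal Z$ contains each element of the union with probability $1/2$, and it has at most $2L$ elements. ∎

**Lemma 6.7 (Soundness).** If $\varphi$ is unsatisfiable and $|\mathcal K|\le EL/10$, then $\mathcal K$ opens at most a $1/6$ fraction of the tests.

*Proof.* Call a node *light* if at most $L$ of its keys lie in $\mathcal K$. At most $E/10$ nodes are not light, and each node occurs in a $1/E$ fraction of the tests. So all three nodes are light in at least $9/10$ of the tests.

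Consider a light copy of a left or right vertex. Its tables are indexed by $a\in A^d$. Let $K_a$ be the set of columns of table $a$ whose keys at this node lie in $\mathcal K$. Take the union in Lemma 6.6 and discard the coordinate in $G$. This gives the copy a list of at most $4L$ labels, which does not depend on any test.

Suppose $\mathcal K$ opens a test with three light nodes, and let $T$ be a solution supported on keys in $\mathcal K$. Every table of $T$ has size at most $L$, so Lemma 6.5 provides a set $Z$. By normalization, $|Z|$ is odd. Put
$$\pi(x_0,x_1,\dots,x_d)=(x_0,\pi_1(x_1),\dots,\pi_d(x_d)).$$
At a point with only left seeds, $T_a=(\phi_a)_*Z$. At a point with only right seeds, $T_a=(\phi_a)_*(\pi_*Z)$. Hence $Z$ belongs to the space $\mathcal Z$ of the left copy, and $\pi_*Z$ belongs to that of the right copy.

The set $\pi_*Z$ has odd size, so it contains $\pi(\xi)$ for some $\xi\in Z$. The two lists therefore contain a pair of labels that satisfies the edge.

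Now label each vertex independently, by choosing a uniform copy and then a uniform label from its list. Use an arbitrary label if that copy has no list or an empty one. If a $\theta$ fraction of the tests are opened and have three light nodes, this labeling satisfies at least a $\theta/(16L^2)$ fraction of the edges in expectation. By Theorem 2.1,
$$\theta\le16L^2\,2^{-\beta t}\le1/16.$$
In total, at most a $1/10+1/16<1/6$ fraction of the tests are opened. ∎

The system has at most $E^3$ tests, each of size $2^{O(r)}$, and it can be written down in time $(E2^r)^{O(1)}$. Together with Lemmas 6.3 and 6.7, this proves Theorem 5.2.
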